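\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Oo}{\mathcal O}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\g}{\mathfrak g}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[The relative cone conjecture in generic Picard number two]{The relative Morrison-Kawamata cone conjecture in generic Picard number two}
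\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the nef cone conjecture for every klt Calabi-Yau fiber space whose generic fiber has Picard number at most two, in every relative dimension. The main step shows that an irrational nef ray on such a fiber is an eigenray of an automorphism. It rests on a two-sided estimate for the second Chern class. We also show that the nef cone conjecture passes from the generic fiber to the fibration, with no assumption on movable cones.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A good minimal model is a Calabi-Yau fibration over its canonical model. The cone theorem says nothing about the curves in the fibers, and the following conjecture is expected to take its place \cite{Mor93,Kaw97,Tot10}.

\begin{conjecture}[Morrison-Kawamata cone conjecture]\label{conj}
Let $(X,\Delta)\to S$ be a klt Calabi-Yau fiber space.
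\begin{enumerate}
\item The effective nef cone $\Nef^e(X/S)$ has a rational polyhedral fundamental domain under $\Aut(X/S,\Delta)$, and $X/S$ has finitely many contractions up to this group.
\item The effective movable cone has such a domain under the pseudo-automorphism group, and there are finitely many minimal models up to isomorphism.
\end{enumerate}
\end{conjecture}

The conjecture is known for surfaces \cite{Tot10}, abelian varieties \cite{PS12}, hyperk\"ahler manifolds \cite{Mar11,AV17} and rationally connected pairs \cite{XuF26}. Li and Zhao \cite{LZ25} and Li \cite{Li23} showed how (2) passes from the generic fiber to a fibration. Their work leaves the generic fiber itself as the main problem.

That problem is already present in Picard number two. Oguiso \cite{Ogu14} showed that the automorphism group of a Calabi-Yau manifold of Picard number two and odd dimension is finite. Lazi\'c and Peternell \cite{LP13} and Zhang \cite{Zha14} proved the conjecture in Picard number two when the relevant group is infinite. These results leave open whether the nef cone can have an irrational ray when the group is finite. We answer this question and obtain the following.

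\begin{theorem}\label{thm: main}
Let $(X,\Delta)\to S$ be a klt Calabi-Yau fiber space whose generic fiber $X_\eta$ has Picard number at most two. Then Conjecture \ref{conj}(1) holds.
\end{theorem}

There is no restriction on the dimension, on $\rho(X/S)$, or on the Picard number of the geometric generic fiber. The theorem combines a statement about the fiber with a statement about the fibration. Below, $K$ denotes the function field of a complex variety.

\begin{theorem}\label{thm: ray}
Let $Y$ be a klt Calabi-Yau variety over $K$ of dimension $n$ with $\rho(Y)=2$. Suppose that $\Nef(Y)$ has an irrational extremal ray. Then $n$ is even, the form $D^n$ is a multiple of the $(n/2)$-th power of a quadratic form, and some $K$-automorphism of $Y$ has infinite order on $N^1(Y)$.
\end{theorem}

\begin{theorem}\label{thm: lift}
Let $(X,\Delta)\to S$ be a klt Calabi-Yau fiber space. Suppose that there is a rational polyhedral cone $P_\eta\subset\Eff(X_\eta)$ with $\Aut(X_\eta,\Delta_\eta)\cdot P_\eta\supset\Amp(X_\eta)$. Then Conjecture \ref{conj}(1) holds.
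\end{theorem}

Together with \cite{Li23}, Theorem \ref{thm: ray} also has a consequence for minimal models.

\begin{corollary}\label{cor: models}
Let $(X,\Delta)\to S$ be a terminal Calabi-Yau fiber space with $\rho(X_\eta)\le2$. If $(X_\eta,\Delta_\eta)$ has finitely many small $\Q$-factorial modifications up to isomorphism, then $(X/S,\Delta)$ has finitely many minimal models up to isomorphism.
\end{corollary}

These results fall short of the full conjecture. We do not prove (1) in generic Picard number three or more. In Picard number two, we do not exclude an infinite chain of pairwise non-isomorphic flops.

Theorem \ref{thm: ray} follows from an estimate that holds in any Picard number. Irreducibility is defined in Section \ref{subsec: CY}. So is the number $m(L)$, which is roughly the least $L$-degree of a divisor.

\begin{theorem}\label{thm: c2}
For $n\ge3$ there are positive constants $C_0,c,C$, depending only on $n$, with the following property. Let $Y$ be an irreducible Calabi-Yau variety over $K$ of dimension $n$. Let $L$ be an ample $\Q$-divisor with $1\le L^n\le2$ and $m(L)\ge C_0$. Then
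\[
c\le c_2(Y)\cdot L^{n-2}\le C .
\]
\end{theorem}

We explain the idea. Let $\xi$ span an irrational nef ray, and suppose that $(\xi+tA)^n$ has order $t^{bn}$ as $t\to0$. Galois conjugation gives $b\le1/2$. If $b=1/2$, there are infinitely many ample classes of the same volume, and they produce automorphisms. If $b<1/2$, a lattice argument shows that $m(L)\to\infty$ along suitable rescalings $L$ of $\xi+tA$. Theorem \ref{thm: c2} then forces a polynomial in $t$ to vanish to a non-integral order.

The two inequalities in Theorem \ref{thm: c2} need different arguments.

(1) For the upper bound, we first show that the Seshadri constant of $L$ is bounded below, since otherwise there is a foliation whose canonical class has small degree. A dimension count along the diagonal then makes a bounded twist of $\Omega_Y$ nef on a general surface.

(2) For the lower bound, we show that if $c_2$ is small, then a small twist of $\Omega_Y$ has many symmetric differentials. We contradict this using a jet theorem of Hu, Ji and Liu \cite{HJL26} and a study of foliations based on the Atiyah class.

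The projective bundle over two points used in (2) is due to OpenAI \cite{Ope26a}, who introduced it to prove nonvanishing. Jets along the diagonal are used by K.~Xu \cite{XuK26} to bound Picard numbers. The construction of a fibration from a gap in local positivity goes back to \cite{EKL95,HK03}. The use of $\Aut^0(X_\eta)$ in Theorem \ref{thm: lift} follows \cite{Kaw97,Li23}.

Theorems \ref{thm: main} and \ref{thm: lift} and Corollary \ref{cor: models} rely on the recent preprints on good minimal models and semiampleness quoted in Theorem \ref{thm: MMP}. Theorems \ref{thm: ray} and \ref{thm: c2} do not use Theorem \ref{thm: MMP}.

Section \ref{sec: pre} fixes notation and collects the results that we quote. Section \ref{sec: gap} constructs foliations from gaps between successive minima. Sections \ref{sec: cot} and \ref{sec: fol} prove Theorem \ref{thm: c2}. Section \ref{sec: two} proves Theorem \ref{thm: ray}, and Section \ref{sec: rel} treats fibrations.

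\section{Preliminaries}\label{sec: pre}

A klt Calabi-Yau fiber space is a projective morphism $f:X\to S$ with connected fibers between normal quasi-projective complex varieties, together with a $\Q$-divisor $\Delta$. We require that $X$ be $\Q$-factorial, that $(X,\Delta)$ be klt, and that $K_X+\Delta\sim_\Q0/S$. We put $\Nef^e=\Nef\cap\Eff$, and write $\Nef^+$ for the convex hull of the rational points of $\Nef$. Fundamental domains refer to the image of the group in $\mathrm{GL}(N^1)$.

We fix an abstract isomorphism $\bar K\cong\C$. Points, curves and metrics on a $K$-variety $Y$ are taken on $\bar Y=Y_{\bar K}$. Divisors and linear systems on $Y$ are defined over $K$ unless stated otherwise. Tensor operations on singular varieties are reflexive.

\subsection{Calabi-Yau varieties over a field}\label{subsec: CY}

A Calabi-Yau variety over $K$ is a geometrically integral, $\Q$-factorial, klt projective variety $Y$ with $K_Y\equiv0$. Write $T$ and $\Omega$ for its tangent and cotangent sheaves. These sheaves and their tensor powers are semistable of degree zero for every polarization \cite{Gue16}.

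By \cite{GGK19,HP19}, $\bar Y$ has a quasi-\'etale cover that is a product of an abelian variety and of varieties with holonomy $\mathrm{SU}(n_j)$ or $\mathrm{Sp}(n_j/2)$, where $n_j\geq 2$. On this cover, and on any further quasi-\'etale cover $Y'$, there is a decomposition
\[
T_{Y'}=T_0\oplus T_1\oplus\dots\oplus T_r .
\]
Here $T_0$ is trivial, and $T_1,\dots,T_r$ are stable and pairwise non-isomorphic. The holonomy group of the Ricci-flat metric is the product of the groups just named. Every holomorphic tensor on the smooth locus is parallel (the Bochner principle).

We take $Y'$ Galois over the $K$-scheme $Y$, with group $\mathcal G$. This group preserves $T_0$ and permutes the other summands. We call $Y$ \emph{irreducible} if $T_0=0$ and $\mathcal G$ permutes $T_1,\dots,T_r$ transitively.

Suppose that $Y$ is irreducible. Then $\Omega$ has no saturated subsheaf over $K$ of intermediate rank with numerically trivial determinant. Also $H^0(Y',\Omega)=0$, so $\Cl(\bar Y)$ is finitely generated. The Galois invariant classes in $\Cl(\bar Y)$ therefore have as image a lattice $\Lambda\subset N^1(Y)_\Q$. Call $M\in\Lambda$ \emph{generically nef} if $M\cdot H^{n-1}\ge0$ for all ample $H$. Define
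\[
m(L)=\inf\{M\cdot L^{n-1}\mid 0\ne M\in\Lambda\text{ is generically nef}\}.
\]

Outside a subset of codimension three, $\bar Y$ has quotient singularities. We regard that open set, and a general complete intersection surface in it, as smooth orbifolds. The symbol $c_2(Y)$ means the orbifold Chern class. It is a multilinear form on $N^1(Y)$. If $c_2(Y)\cdot H^{n-2}=0$ for an ample $H$, then $\bar Y$ is a quasi-\'etale quotient of an abelian variety \cite{LT18}.

\subsection{Sections and local positivity}

We use the following asymptotic form of the Le Potier-Simpson estimate.

\begin{lemma}[{\cite[Theorem 3.3]{Lan04}}]\label{le: LPS}
Let $L$ be an ample $\Q$-divisor on a normal projective $n$-fold. Let $E$ range over torsion-free sheaves with $\rk E=k^{O(1)}$ and $\mu_{\max}(E)\le uL^n$, where $u=O(k)$. Put $u_+=\max(u,0)$. Then, as $k\to\infty$,
\[
h^0(E)\le\rk E\cdot\bigl(u_+^nL^n/n!+o(k^n)\bigr).
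\]
\end{lemma}

Let $N$ be a big and semiample $\Q$-divisor on a smooth projective variety $Z$ of dimension $d$, and let $z$ be a very general point. Let $B_t(z)$ be the intersection of the effective divisors $D\sim_\Q N$ over $\bar K$ with $\mult_zD\ge t$. The successive minima of $N$ are
\[
\ep_j=\inf\{t\mid \codim_zB_t(z)<j\},\qquad \ep_1\ge\dots\ge\ep_d .
\]
The first is the width $w(N)=\sup\mult_zD$, and the last is the Seshadri constant $\ep(N)$. Ambro and Ito \cite{AI20} prove
\begin{equation}\label{eq: AI}
\ep_1\cdots\ep_d\le N^d\le d!\,\ep_1\cdots\ep_d .
\end{equation}
Let $V$ be a component of $B_t(z)$ through $z$ of maximal dimension. By \cite{EKL95} (see \cite[Lemma 5.3]{HJL26}), every effective $D\sim_\Q N$ satisfies
\begin{equation}\label{eq: EKL}
\mult_VD\ge\mult_zD-t .
\end{equation}

On a product, a subscript $1$ or $2$ denotes pullback from that factor.

\begin{theorem}[{\cite[Theorem 4.3]{HJL26}}]\label{thm: HJL}
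Let $W$ be a smooth projective variety of dimension $e\ge2$, let $\mathcal L$ be a $\Q$-divisor, $P$ a Cartier divisor and $q$ a positive integer. On $Z=\Pp_{W\times W}(\Oo(P_1)\oplus\Oo(P_2))$ put $\zeta=\Oo_Z(1)$ and $M=\mathcal L_1+\mathcal L_2+q\zeta$. Suppose that $k\mathcal L$ is Cartier and that $|kM|$ generates $(e+2)k$-jets at a general point. Then for every $x\in W$ there is an effective divisor $D_x\sim_\Q2\mathcal L+qP+K_W$ with $\mult_xD_x\ge1$.
\end{theorem}

\subsection{Minimal models and polarizations}

\begin{theorem}[{\cite[Theorem C]{Ser26}}]\label{thm: Ser}
A complex projective klt variety with numerically trivial canonical divisor has finitely many numerical classes of ample Cartier divisors of given volume, up to automorphisms.
\end{theorem}

\begin{theorem}\label{thm: MMP}
\begin{enumerate}
\item A klt pair with pseudo-effective log canonical divisor has a good minimal model, also in the relative setting \cite{Ope26a}, \cite[Theorem 1.1]{HJL26}.
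\item A nef $\Q$-Cartier divisor on a complex projective klt Calabi-Yau pair is numerically equivalent to a semiample one \cite{Ope26b}.
\end{enumerate}
\end{theorem}

\section{Gaps between successive minima}\label{sec: gap}

We use slopes with respect to movable curve classes. Harder-Narasimhan filtrations exist for these slopes, and tensor products of semistable sheaves are semistable \cite{GKP16}.

\begin{proposition}\label{prop: gap}
There is a constant $C=C(d)$ with the following property. Let $N$ be big and semiample on a smooth projective $K$-variety $Z$ of dimension $d$, and suppose that $w=w(N)>C\ep(N)$. Then there is a foliation $0\ne\F\subsetneq T_Z$ over $K$ with algebraic leaves, whose conormal sheaf $\N^*$ and very general leaf closure $V$ satisfy the following.
\begin{enumerate}
\item $\ep(N)$ is computed by curves contained in $V$.
\item Some effective $D\sim_\Q N$ has $\mult_VD\ge w/C$.
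\item If $\alpha$ is a movable class for which $\Omega_Z$ is semistable of slope zero, then
\[
-c_1(\N^*)\cdot\alpha\le C\,(N\cdot\alpha)/w .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Choose constants $12\le c_1\le\dots\le c_{d-1}$, each large in terms of the preceding ones. If $C\ge\prod c_j$, there is a least $k$ with $\ep_k>c_k\ep_{k+1}$. In this proof, $\lesssim$ hides constants that depend only on $d,c_1,\dots,c_{k-1}$. Thus $w\lesssim\ep_k$. Put $t=2\ep_{k+1}$. Then $3t\le\ep_k/2$, and $\codim_zB_{t'}(z)=k$ for $t\le t'\le\ep_k/2$.

Step 1. We construct the foliation.

Let $V$ be a component of $B_t(z)$ through $z$ of codimension $k$. It is also a component of $B_{3t}(z)$. Let $y\in V$ be very general, so that $y$ is very general in $Z$. By \eqref{eq: EKL}, a divisor with multiplicity at least $3t$ at $z$ has multiplicity at least $t$ at $y$. Hence $B_t(y)\subset B_{3t}(z)$. Near $y$ the right side is $V$, and the left side has a component of codimension $k$. So $B_t(y)=V$ near $y$.

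It follows that exactly one of the subvarieties $V$ passes through a very general point. They are the fibers of a rational map. The construction is canonical, so the resulting foliation is defined over $K$. A curve $\Gamma\ni z$ with $N\cdot\Gamma<t\mult_z\Gamma$ lies in $B_t(z)$, which proves (1).

Step 2. We bound the volume and the width of a leaf.

The divisors with multiplicity at least $\ep_k/2$ at $z$ cut out $V$ generically. By \eqref{eq: EKL}, they have multiplicity at least $\ep_k/3$ along $V$. This proves (2). By B\'ezout's inequality, it also gives
\begin{equation}\label{eq: leaf}
w^k\,(N^{d-k}\cdot V)\lesssim N^d .
\end{equation}
From now on, identify $V$ with a general fiber of a resolution of the rational map. Restricting divisors to $V$ shows that $\ep_j(N|_V)\ge\ep_{j+k}(N)$. Apply \eqref{eq: AI} to both $N$ and $N|_V$, and use \eqref{eq: leaf}. We get
\[
w_V:=w(N|_V)\lesssim\ep_{k+1}\le w/c_k .
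\]

Step 3. We prove (3).

Put $\theta=-c_1(\N^*)\cdot\alpha$. Let $\mu_1,\dots,\mu_k$ be the Harder-Narasimhan slopes of $\N^*$, repeated according to rank. Then $\mu_i\le0$ and $\sum\mu_i=-\theta$. The slopes of $\Omega_\F=\Omega_Z/\N^*$ are non-negative with sum $\theta$, so each is at most $\theta$.

Choose coordinates $u_1,\dots,u_k$ on the base, centered at the image of $z$, whose differentials at $z$ are adapted to the Harder-Narasimhan filtration. Complete them by coordinates $x_1,\dots,x_{d-k}$ along $V$. Order the monomials $u^ax^b$ first by $|a|$, then by $|b|$, then by $\sum a_i\mu_i$, and finally lexicographically in $(a,b)$. Let $E_m$ be the set of exponents of the smallest monomials of sections of $mN$. Then $\#E_m=h^0(mN)$.

Outside a subset of codimension two, $\F$ is a regular foliation. There we filter the trivial bundle $H^0(mN)\otimes\Oo_Z$ by the order of vanishing along the leaf, and then by the order of the leading coefficient at the point. The graded pieces embed in
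\[
\Sym^{|a|}\N^*\otimes\Sym^{|b|}\Omega_\F\otimes\Oo(mN).
\]
Refine this filtration by the one induced from $\N^*$. The total degree is zero, so
\begin{equation}\label{eq: wronski}
0\le\sum_{(a,b)\in E_m}\Bigl(mN\cdot\alpha+\sum_ia_i\mu_i+|b|\,\theta\Bigr).
\end{equation}

Let $(a,b)\in E_m$. Then $|a|\le wm$. The coefficient of $u^a$ in the leading form along $V$ is a section of $mN|_V$ with smallest monomial $x^b$. Hence $|b|\le w_Vm$, and $b$ takes at most $h^0(V,mN)$ values. So the number of exponents with $a_i\le\kappa wm$ is at most
\[
(\kappa wm+1)(wm+1)^{k-1}h^0(V,mN).
\]
By \eqref{eq: leaf}, this is at most $\#E_m/2$ for large $m$ and some $\kappa\gtrsim1$. Thus each $a_i$ has average at least $\kappa wm/2$. Now \eqref{eq: wronski} gives $(\kappa w/2-w_V)\theta\le N\cdot\alpha$. We choose $c_k$ so large that $w_V\le\kappa w/4$, and (3) follows.
\end{proof}

\section{Positivity of the cotangent sheaf}\label{sec: cot}

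In this section and the next, $Y$ and $L$ are as in Theorem \ref{thm: c2}. The constant $C_0$ is enlarged finitely many times. Constants depend only on $n$ unless stated otherwise. Put $n_j=\rk\Sym^j\Omega$; this notation replaces that of Section \ref{subsec: CY}. Let $Y^\circ$ be the smooth locus, let $W^\circ=\Pp(\Omega_{Y^\circ})$, and let $P$ be the tautological class. The sections of $jP$ are those of $\Sym^j\Omega$.

Fix $h$ so large and divisible that $hL$ is very ample and $\Omega$ stays semistable on general complete intersections of members of $|hL|$. Let $\Sigma$ be a very general complete intersection surface of this kind.

\begin{proposition}\label{prop: nef}
There is a constant $C_1$ such that the twists of $\Omega|_\Sigma$ and $T|_\Sigma$ by $C_1L$ are nef. In particular, $c_2(Y)\cdot L^{n-2}\le C$.
\end{proposition}

\begin{proof}
Step 1. The Seshadri constant of $L$ is bounded below.

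We have $w(L)\ge1$ by \eqref{eq: AI}. If $\ep(L)$ is small, apply Proposition \ref{prop: gap} on a resolution, with $\alpha=L^{n-1}$. The class $M=-c_1(\N^*)$ on $Y$ is generically nef, because $\N^*\subset\Omega$. It is nonzero, because $Y$ is irreducible. Its degree is bounded by Proposition \ref{prop: gap}(3), contrary to $m(L)\ge C_0$. So there is a rational constant $\theta>0$ with $\ep(L)>\theta$.

Step 2. We construct symmetric differentials.

Let $m$ be large and divisible. Choose a subspace $V_2\subset H^0(mL)$ that maps isomorphically onto the jets of order less than $\theta m$ at a general point. Let $R$ be a large constant, to be fixed in Step 3. Put $V_1=H^0(RmL)$ and $m'=(R+1)m$.

Filter $V_1\otimes V_2$ by the order of vanishing along the diagonal of $Y^\circ\times Y^\circ$. Every nonzero element has order less than $\theta m$. The $j$-th graded piece is a space of sections of $\Sym^j\Omega\otimes\Oo(m'L)$. Let $r_j$ be the rank of the subsheaf that it generates. Since $\dim V_2=\sum_{j<\theta m}n_j$, Lemma \ref{le: LPS} gives
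\[
R^n\sum_{j<\theta m}n_j\le(1+o(1))(R+1)^n\sum_{j<\theta m}r_j .
\]
So there is a $j$ with $\theta m/2\le j<\theta m$ and $r_j\ge(1-3n/R)n_j$. Fix it and put $r=r_j$. The wedge product of $r$ generically independent sections is a nonzero section
\[
\sigma\in H^0\bigl(Y,\textstyle\bigwedge^r\Sym^j\Omega\otimes\Oo(rm'L)\bigr).
\]
The ratio $m'/j$ is bounded in terms of $R$ and $\theta$.

Step 3. The section $\sigma$ vanishes to high order along very unstable curves.

Let $\Gamma$ be a smooth projective curve with a non-constant map to the orbifold $\Sigma$. Put $a=\mu_{\max}(\Omega|_\Gamma)-\mu_{\min}(\Omega|_\Gamma)$, and suppose that
\begin{equation}\label{eq: unstable}
a\ge4n\,(m'/j)\,L\cdot\Gamma .
\end{equation}
The bundle $\Omega|_\Gamma$ has degree zero, so $\mu_{\min}\le-a/n$. After a finite cover of $\Gamma$, it has a quotient line bundle of degree at most $-a/2n$. This lifts $\Gamma$ to $\Pp(\Omega)$ with $P\cdot\Gamma\le-a/2n$.

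By the Euler sequence, all slopes of $\Omega_{\Pp(\Omega)}|_\Gamma$ are at most $a$. A section of $jP+m'L$ with order $u$ along $\Gamma$ has as leading term a nonzero section of $\Sym^u\Omega_{\Pp(\Omega)}\otimes\Oo(jP+m'L)$ on $\Gamma$. Hence $ua\ge ja/2n-m'L\cdot\Gamma$, and so $u\ge j/4n$.

Let $y\in Y^\circ$ be the image of a general point of $\Gamma$. Take affine fiber coordinates $v$ centered at the lift of $y$, and write a section as $\sum c_\beta v^\beta$. If $|\beta|\le j/8n$, then $c_\beta$ vanishes to order at least $j/8n$ at $y$. These $\beta$ make up a proportion at least $\kappa=\kappa(n)>0$ of all $n_j$ monomials. Fix $R\geq 6n/\kappa$. Then every $r\times r$ minor involves at least $\kappa n_j/2$ of them. Therefore
\begin{equation}\label{eq: order}
\mult_y\sigma\ge\kappa jn_j/16n .
\end{equation}

Step 4. We conclude.

Let $B$ be the divisorial part of the locus where \eqref{eq: order} holds. It is defined over $K$. Semistability gives
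\[
(\kappa jn_j/16n)\,B\cdot L^{n-1}\le rm'L^n .
\]
So the degree of $B$ is bounded, and $B=0$ because $m(L)\ge C_0$. The locus \eqref{eq: order} thus has codimension at least two and meets $\Sigma$ in a finite set. Hence no curve satisfies \eqref{eq: unstable}, which proves nefness. Finally, on $\Pp(\Omega|_\Sigma)$ we have
\[
0\le(P+C_1L)^{n+1}=\tbinom{n+1}2C_1^2\,L^2\cdot\Sigma-c_2(Y)\cdot\Sigma .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop: sections}
For every rational $\delta>0$ there is a constant $c(n,\delta)>0$ with the following property. If $c_2(Y)\cdot L^{n-2}\le c(n,\delta)$ and $k$ is large and divisible, then the global sections of $\Sym^k\Omega\otimes\Oo(k\delta L)$ generate a subsheaf of rank at least $n_k/2$.
\end{proposition}

\begin{proof}
Put $\gamma=c_2(Y)\cdot L^{n-2}$, which is non-negative by Bogomolov's inequality. Let $\bar Y=Y_n\supset\dots\supset Y_2=\Sigma$ be cut out by very general members of $|hL|$. For $u\in h\mathbb Z$, put $E(u)=\Sym^k\Omega\otimes\Oo(uL)$ and
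\[
\psi_i(u)=h^0(Y_i,E(u))-h^1(Y_i,E(u)).
\]
The restrictions are reflexive, so $\psi_i(u)=0$ for $u\ll0$. The long exact sequence gives $\psi_i(u)\ge\psi_i(u-h)+\psi_{i-1}(u)$. Iterating, we get
\begin{equation}\label{eq: sum}
h^0(Y,E(u))\ge\sum_{l\ge0}\binom{l+n-3}{n-3}\psi_2(u-lh).
\end{equation}

Suppose first that $u<-C_1(k+n)$. Then $h^0(\Sigma,E(u))=0$ by semistability. The class $(k+n)\Oo(1)-uL$ is ample on $\Pp(T|_\Sigma)$ by Proposition \ref{prop: nef}. Serre duality and Kodaira vanishing on this orbifold give $h^1(\Sigma,E(u))=0$. So $\psi_2(u)=0$.

For the remaining $u=O(k)$, write $\psi_2=\chi-h^2$. Compute $\chi$ by Riemann-Roch. Bound $h^2$ by Serre duality and Lemma \ref{le: LPS} on $\Sigma$. This gives
\[
\psi_2(u)\ge n_kh^{n-2}\bigl(u_+^2L^n/2-k^2\gamma-o(k^2)\bigr).
\]
Now \eqref{eq: sum} yields
\[
h^0(Y,E(k\delta))\ge n_kk^n\bigl(\delta^nL^n/n!-C\gamma(\delta+C_1)^{n-2}-o(1)\bigr).
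\]
Apply Lemma \ref{le: LPS} to the subsheaf generated by these sections. If $\gamma$ is small in terms of $n$ and $\delta$, its rank is at least $n_k/2$.
\end{proof}

\section{Foliations on the bundle over two points}\label{sec: fol}

Let $Z^\circ=\Pp_{W^\circ\times W^\circ}(\Oo(P_1)\oplus\Oo(P_2))$, with tautological class $\zeta$. It is a fiber bundle over $Y^\circ\times Y^\circ$. Its fiber $Z_0$ over $(y,y')$ is a compactification of
\[
\bigl((T_y\setminus0)\times(T_{y'}\setminus0)\bigr)/\C^* .
\]
A foliation on $Z^\circ$ or $W^\circ$ is \emph{vertical} if it is tangent to the fibers over $Y^\circ\times Y^\circ$ or $Y^\circ$. A \emph{slice} is a fiber of one of the two projections $Z^\circ\to W^\circ$.

Let $\F$ be a foliation on $Z^\circ$ over $K$, with normal sheaf $\N$. Since $\Cl(\bar Y)$ is finitely generated, $\det\N$ is the sum of a class $M_1+M_2$, pulled back from the two factors, and an integral combination of $P_1,P_2,\zeta$. We call $M_1,M_2\in\Lambda$ the \emph{base classes} of $\F$. A foliation on $W^\circ$ has one base class.

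\begin{lemma}\label{le: foliation}
The base classes are generically nef. Suppose that they are numerically trivial. Then a foliation on $Z^\circ$ either is vertical or has leaves that contain slices. A foliation on $W^\circ$ either is vertical or equals $T_{W^\circ}$.
\end{lemma}

\begin{proof}
A foliation on $W^\circ$ with leaves $V$ gives one on $Z^\circ$, whose leaves are the preimages of $V\times\{\mathrm{pt}\}$. Its second base class is numerically trivial. So it suffices to treat $Z^\circ$.

Step 1. We take the leading term of a defining form.

Put $U=Y^\circ\times Y^\circ$ and $k=\rk\N$. The foliation is the kernel of a form $\omega\in H^0(\Omega^k_{Z^\circ}\otimes\det\N)$ that is decomposable at a general point. Filter forms by the number of differentials coming from $U$. The leading term of $\omega$ is a nonzero section
\[
\omega_0\in H^0\bigl(U,\Omega_U^a\otimes\mathcal H_{k-a}\otimes\Oo(M_1+M_2)\bigr).
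\]
Here $\mathcal H_l$ is the bundle associated with the representation $H^0(Z_0,\Omega^l_{Z_0}\otimes\det\N)$ of $\mathrm{GL}_n\times\mathrm{GL}_n$. Restrict to either factor and use semistability. This shows that $M_1$ and $M_2$ are generically nef.

Suppose now that they are numerically trivial, hence torsion. Pass to a cover $Y'$ as in Section \ref{subsec: CY} on which they are trivial, and keep the notation. Let $G$ be the complexified holonomy group of $U$. Its Lie algebra is $\g=\bigoplus\g_j$, where $j$ runs over the summands $T_j$ of both factors. By the Bochner principle, $\omega_0$ is given by a $G$-invariant vector.

Step 2. We use the Atiyah class.

Contraction with vector fields on $Z_0$ defines a $G$-equivariant map
\[
\Phi:\Omega_U\otimes\g\to\Omega_U^{a+1}\otimes\mathcal H_{k-a-1},\qquad\Phi(\vartheta\otimes\gamma)=\vartheta\wedge\iota_\gamma\omega_0 .
\]
In each local holomorphic trivialization of the principal $G$-bundle, $\omega_0$ has a constant lift to a form on $Z^\circ$. To first order in the filtration, two such lifts differ by $\pm\Phi$ applied to the Atiyah cocycle. Since $\omega$ is a global lift, $\Phi$ kills the Atiyah class.

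The Atiyah class is represented by the curvature of the K\"ahler metric. This is a $(0,1)$-form with values in
\[
\g^{(1)}=(\Omega_U\otimes\g)\cap(\Sym^2\Omega_U\otimes T_U)=\bigoplus\g_j^{(1)} .
\]
For $\mathfrak{sl}$, the summand $\g_j^{(1)}$ is the traceless part of $\Sym^2T_j^*\otimes T_j$. For $\mathfrak{sp}$, it is $\Sym^3T_j^*$. These representations of $G$ are irreducible and pairwise non-isomorphic.

Suppose that $\Phi$ is nonzero on some $\g_j^{(1)}$. Then it is split injective there, so the Atiyah class of $T_j$ vanishes. Thus $T_j$ has a holomorphic connection on the smooth locus. The connection extends to the orbifold charts, so $c_2(T_j)\cdot L^{n-2}=0$. By transitivity, the same holds for all summands of $T_{Y'}$. Then $\bar Y$ is a quotient of an abelian variety, which is impossible. Hence $\Phi(\g^{(1)})=0$.

Step 3. We determine the leaves.

At a general point $z\in Z^\circ$ we have $\omega_0=\omega_h\otimes\omega_v$. The kernel of $\omega_h$ is the image of $\F_z$ in $T_U$, and the kernel of $\omega_v$ is the vertical part of $\F_z$. Let $e\in\ker\omega_h$ and $\gamma\in\g^{(1)}$. Contracting $\Phi(\gamma)=0$ with $e$ shows that the vector field $\gamma(e)\in\g$ is tangent to $\F$ at $z$.

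Suppose that $\F$ is not vertical, and say that $\F_z$ has nonzero image in the tangent space of the first factor. The set of summands of that factor in which $\F_z$ has nonzero image is $\mathcal G$-invariant. So it consists of all of them.

For nonzero $e_j,v_j\in T_j$, the vectors $\gamma(e_j)v_j$ with $\gamma\in\g_j^{(1)}$ fill $T_j$. Indeed, the dual map sends a covector $u$ to the product $e_jv_ju\in\Sym^3T_j$ in the symplectic case. In the other case it sends $u$ to the traceless part of $e_jv_j\otimes u$. Both maps are injective, because $\rk T_j\ge2$. It follows that $\F$ contains the tangent spaces of the fibers of $Z^\circ\to Y^\circ\times W^\circ$.

So $\F$ is pulled back from a foliation $\F'$ on $Y^\circ\times W^\circ$. Its defining form is a sum $\sum\omega'_l$, where $\omega'_l$ lies in the tensor product of $H^0(Y',\Omega^l)$ with a space of twisted forms on $W^\circ$. The first nonzero term determines the image of $\F'$ in $T_{Y'}$. By the Bochner principle, this image is invariant under holonomy. It is therefore a sum of summands $T_j$, and hence all of $T_{Y'}$. Thus $\omega'_0\ne0$.

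Also $\omega'_1=0$, because $H^0(Y',\Omega)=0$. For a decomposable form, these two conditions say that its kernel contains $T_{Y'}$. So the leaves of $\F$ contain slices.
\end{proof}

Let $M$ be a $\Q$-divisor on $Z^\circ$. A \emph{minorant} of $M$ is a big and semiample $\Q$-divisor $N$ on a smooth projective model dominating a compactification of $Z^\circ$, such that $M-N$ is $\Q$-linearly equivalent to an effective divisor over $Z^\circ$. We use the same term on $W^\circ$.

\begin{lemma}\label{le: base}
Let $M$ be the sum of $a(L_1+L_2)$ and a combination of $P_1,P_2,\zeta$. Let $N$ be a minorant of $M$ to which Proposition \ref{prop: gap} applies. If $m(L)>2Ca/w(N)$, then the base classes of the resulting foliation are numerically trivial. The same holds on $W^\circ$ for $M=aL+bP$.
\end{lemma}

\begin{proof}
Let $\Gamma\subset Y^\circ$ be a general complete intersection curve of members of $|hL|$. Then $\Omega|_\Gamma$ is semistable of degree zero, so it and its dual are nef. On $W_\Gamma=\Pp(\Omega|_\Gamma)$, the class $P$ is nef and $P^n=0$.

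On $W^\circ$ take $\alpha=P^{n-1}\cdot W_\Gamma$. On $Z^\circ$ take for $\alpha$ the product $\zeta\cdot P_1^{n-1}$ on the preimage of $W_\Gamma\times\{\mathrm{pt}\}$. In both cases $\alpha$ is a limit of classes of moving curves that avoid any given subset of codimension two. So it defines a movable class on the model that carries $N$.

The tautological classes have degree zero on $\alpha$. By the Euler sequences, the cotangent bundle is an iterated extension of $\alpha$-semistable bundles of slope zero. We have $N\cdot\alpha\le aL\cdot\Gamma$ and $c_1(\N)\cdot\alpha=M_1\cdot\Gamma$. Proposition \ref{prop: gap}(3) gives $M_1\cdot L^{n-1}\le2Ca/w(N)$. Hence $M_1\equiv0$ by Lemma \ref{le: foliation} and the definition of $m(L)$. The argument for $M_2$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: c2}]
The upper bound is Proposition \ref{prop: nef}. For the lower bound, let $\tau$ be a large integer, to be fixed in terms of $n$. Put
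\[
q=\tau^{4n},\qquad\lambda=\tau^{3-4n},\qquad\delta=\frac{\lambda}{4q},\qquad v=\lambda^nq^{n-1}=q^{-1/4}.
\]
The constants $c,C$ below do not depend on $\tau$. We choose $C_0$ after $\tau$, so that Lemma \ref{le: base} applies to the minorants that occur. Suppose that $c_2(Y)\cdot L^{n-2}\le c(n,\delta)$. We derive a contradiction.

Fix a large $k$ as in Proposition \ref{prop: sections}. Let $k\mathcal P$ be the free part of $|k(P+\delta L)|$ on a resolution. On a general fiber $\Pp^{n-1}$, this system restricts to a space of forms of degree $k$ and dimension at least $n_k/2$. For $k$ large, such a space defines a generically finite map whose image has degree at least $n_k/2-n$. Hence $\mathcal P^{n-1}\ge c$ on the fiber.

Step 1. We bound the multiplicities of $G=3\lambda L+3qP$.

Let $w(G)$ be the supremum of the multiplicities, at a very general point of $W^\circ$, of effective divisors $\Q$-linearly equivalent to $G$. We claim that
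\begin{equation}\label{eq: wG}
w(G)\le Cv^{1/(2n-1)} .
\end{equation}
Let $lN'$ be the free part of $|lG|$, for $l$ large and divisible. Then $N=(N'+q\mathcal P+\lambda L)/2$ is a minorant of $G$. It suffices to prove the bound for $w(N)$.

We have $cv\le N^{2n-1}\le Cv$, where the upper bound comes from Lemma \ref{le: LPS}. On a general fiber, $N$ has volume at least $cq^{n-1}$ and width at most $3q$. By \eqref{eq: AI}, its Seshadri constant there is at least $cq$.

Suppose that Proposition \ref{prop: gap} applies to $N$. By Lemmas \ref{le: foliation} and \ref{le: base}, the foliation is vertical. Proposition \ref{prop: gap}(1) then gives $\ep(N)\ge cq$. This contradicts $\ep(N)^{2n-1}\le Cv$ when $\tau$ is large. Therefore $w(N)\le C\ep(N)\le Cv^{1/(2n-1)}$, as claimed.

Step 2. We generate jets on $Z^\circ$.

Put $\mathcal L=\lambda L+qP$ and $M=\mathcal L_1+\mathcal L_2+q\zeta$. The two sections of the $\Pp^1$-bundle have classes $\zeta-P_1$ and $\zeta-P_2$. Combine their $k$-th multiples with members of $|k(P+\delta L)|$ and $|k\delta L|$ on the two factors. This gives a pencil in $|k\zeta+k\delta(L_1+L_2)|$ of degree $k$ on a general $\Pp^1$. Let $k\mathcal H$ be its free part. Since $2q\delta=\lambda/2$, the divisor
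\[
N=q(\mathcal P_1+\mathcal P_2+\mathcal H)+\tfrac\lambda2(L_1+L_2)
\]
is a minorant of $M$. With $d=4n-1$, we have $N^d\ge cv^2q=cq^{1/2}$. On a general fiber $Z_0$, the volume of $N$ is at least $cq^{2n-1}$ and its width is at most $Cq$. So its Seshadri constant there is at least $cq$.

We claim that $\ep(N)>2n+1$ when $\tau$ is large. If Proposition \ref{prop: gap} does not apply, then $\ep(N)\ge w(N)/C\ge cq^{1/2d}$. If it applies and the foliation is vertical, then $\ep(N)\ge cq$.

In the remaining case, the leaves contain slices by Lemmas \ref{le: foliation} and \ref{le: base}. By Proposition \ref{prop: gap}(2), some section of some $lM$ vanishes to order at least $lw(N)/C$ along a very general slice. We have
\[
H^0(Z^\circ,lM)=\bigoplus_{j=0}^{lq}H^0(W^\circ,l\mathcal L+jP)\otimes H^0(W^\circ,l\mathcal L+(lq-j)P).
\]
So a nonzero section of some $l\mathcal L+jP$ vanishes to that order at a very general point of $W^\circ$. The class $lG-(l\mathcal L+jP)$ is $\Q$-effective, because $P+\delta L$ is. Hence $w(N)\le Cw(G)$. By \eqref{eq: wG}, this contradicts $w(N)\ge cq^{1/2d}$. The claim follows.

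Step 3. We apply Theorem \ref{thm: HJL}.

Let $W$ be a smooth projective compactification of $W^\circ$ that maps to $Y$ and whose boundary $E$ is a divisor. Extend $P$ to a Cartier divisor on $W$. Add a large multiple of $E$ to $\mathcal L$, so that $M-N$ becomes $\Q$-effective on the whole model. This changes nothing over $W^\circ$.

By Step 2, $|lM|$ generates $(2n+1)l$-jets at a general point for $l$ large and divisible. Since $\dim W=2n-1$, Theorem \ref{thm: HJL} applies. On $W^\circ$ we have $K_W\sim_\Q-nP$. So we obtain an effective divisor of class $2\lambda L+(3q-n)P$ with multiplicity at least $1$ at a very general point. As $\lambda L+nP$ is $\Q$-effective, $w(G)\ge1$. This contradicts \eqref{eq: wG} when $\tau$ is large.
\end{proof}

\section{Calabi-Yau varieties of Picard number two}\label{sec: two}

\begin{proof}[Proof of Theorem \ref{thm: ray}]
Let $\xi$ span an irrational extremal ray of $\Nef(Y)$. It is not big. Otherwise we could write it as the sum of an ample class and an effective divisor $E$. The extremal ray of curves orthogonal to $\xi$ would then be negative for the klt pair $(Y,\epsilon E)$, hence rational by the cone theorem.

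Fix an ample Cartier divisor $A$ and put $\xi_t=\xi+tA$. Let $e\ge1$ be the order of vanishing of $\xi_t^n$ at $t=0$. The binary form $D^n$ has rational coefficients, and $\xi$ is an irrational root of multiplicity $e$. So $e\le n/2$. If equality holds, then $D^n$ is a multiple of $Q^{n/2}$ for an anisotropic indefinite rational quadratic form $Q$.

In Steps 1--3 we show that $e=n/2$. Suppose that $e<n/2$, so that $n\ge3$.

Step 1. The variety $Y$ is irreducible.

Use the notation of Section \ref{subsec: CY}. Suppose that the summands of $T_{Y'}$ can be divided into two nonzero $\mathcal G$-invariant groups. They descend to complementary foliations on $Y$ with algebraic leaves. Pull back ample divisors from the two leaf spaces. On a product cover, these divisors come from complementary factors. So they are effective, not big, and not proportional. Both boundary rays of the pseudo-effective cone of $Y$ are then rational. This is false for the ray of $\xi$.

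It remains to exclude $T_{Y'}=T_0$. In that case $Y'$ is an abelian variety and $N^1(Y)_\Q=N^1(Y')_\Q^{\mathcal G}$. Let $A,D$ be a rational basis, and put $\varphi=\varphi_A^{-1}\varphi_D\in\mathrm{End}(Y')_\Q$. The symmetric homomorphism $\varphi_A\varphi^2$ defines another invariant class. So $\varphi$ satisfies a rational quadratic equation. The class $\xi$ is proportional to $D-\vartheta A$ for an irrational eigenvalue $\vartheta$ of $\varphi$. The two conjugate eigenvalues have equal multiplicities, so $e=n/2$. This is a contradiction.

Step 2. We find classes $L$ with $m(L)$ large.

Write classes as $M=x\xi+yA$. Since $\xi$ is irrational, $y\ne0$ for every nonzero $M\in\Lambda$. Consider the norms
\[
|M|_t=t^{1/2}|x|+t^{-1/2}|y| .
\]
Their unit balls all have the same area. So there is a $c'>0$ such that two independent elements of $\Lambda$ never both have norm at most $c'$.

Suppose that for every small $t$ some nonzero element has norm at most $c'$. The line that it spans is then locally constant in $t$, hence constant. This is impossible, as $|M|_t\to\infty$ for fixed $M\ne0$. So there is a sequence $t\to0$ for which every nonzero $M\in\Lambda$ has $|M|_t>c'$. The condition is open, so we may assume that each $\xi_t$ spans a rational ray.

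As $t\to0$, we have
\[
\frac{\xi\cdot\xi_t^{n-1}}{\xi_t^n}\to1-\frac en,\qquad\frac{tA\cdot\xi_t^{n-1}}{\xi_t^n}\to\frac en .
\]
Let $M\ne0$ be generically nef. Testing against $\xi_t$ as $t\to0$ gives $y>0$. Testing against $\xi_1$ gives $x\ge-C'y$, with $C'$ independent of $M$. Hence, along our sequence,
\[
\frac{M\cdot\xi_t^{n-1}}{\xi_t^n}\ge c''\bigl(|x|+y/t\bigr)\ge c''c'\,t^{-1/2},
\]
where $c''>0$ is independent of $M$ and $t$. Let $L_t$ be the multiple of $\xi_t$ by a scalar chosen so that $L_t$ is rational and $1\le L_t^n\le2$. Then $m(L_t)$ is at least a positive constant times $t^{e/n-1/2}$. So $m(L_t)\to\infty$.

Step 3. We compare orders of vanishing.

By Theorem \ref{thm: c2}, the number $c_2(Y)\cdot L_t^{n-2}$ stays between two positive constants along our sequence. Hence the polynomial $c_2(Y)\cdot\xi_t^{n-2}$ vanishes at $t=0$ to order exactly
\[
\frac{e(n-2)}n=e-\frac{2e}n .
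\]
This is not an integer, because $0<2e/n<1$. The contradiction shows that $e=n/2$.

Step 4. We construct an automorphism over $\bar K$.

By Pell's equation, the lattice of Cartier classes has an isometry $u$ for $Q$ that expands the ray of $\xi$. The classes $D_i=u^iA$, for $i\ge0$, lie between $A$ and $\xi$. They are distinct, ample, and of the same volume. By Theorem \ref{thm: Ser}, after passing to a subsequence there are $g_i\in\Aut(\bar Y)$ with $g_iD_0\equiv D_i$.

The Galois group acts on $N^1(\bar Y)$ through a finite group $G$. For $\sigma\in G$, the element $g_i^{-1}\sigma g_i\sigma^{-1}$ lies in the image of the stabilizer of $D_0$ in $\Aut(\bar Y)$. That image is finite. So for infinitely many $i$, these elements form the same function of $\sigma$.

For two such indices, $g_jg_i^{-1}$ commutes with $G$ on $N^1(\bar Y)$. It therefore preserves $N^1(Y)$, and it sends $D_i$ to $D_j$. We obtain an infinite group of integral isometries of $Q$. Hence some $g\in\Aut(\bar Y)$ commutes with $G$ on $N^1(\bar Y)$ and has infinite order on $N^1(Y)$.

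Step 5. We descend a power of $g$ to $K$.

Let $B=\Aut^0(\bar Y)$. It is an abelian variety; see \cite[\S4]{Li23}. The kernel $F$ of the action of $\Aut(\bar Y)/B$ on $N^1(\bar Y)$ is finite. Replace $g$ by a power that centralizes $F$. For every $\sigma$ in the Galois group we have $\sigma(g)\in gF$ modulo $B$. So, after replacing $g$ by $g^{|F|}$, we have $\sigma(g)=b_\sigma g$ for a cocycle $b_\sigma\in B(\bar K)$.

The class of this cocycle is killed by some integer $r$. After multiplying $g$ by an element of $B$, we may assume that $b_\sigma\in B[r]$. Let $s$ be the order of conjugation by $g$ on $B[r]$. The cocycle of $g^{rs}$ is $\sum_{i<rs}g^i(b_\sigma)=0$. Thus $g^{rs}$ is defined over $K$.
\end{proof}

\section{Relative and generic cone conjectures}\label{sec: rel}

\subsection{From the generic fiber to the fibration}

\begin{proof}[Proof of Theorem \ref{thm: lift}]
Let $\pi:(\tilde X,\tilde\Delta)\to(X,\Delta)$ be a $\Q$-factorial terminalization. Let $\tilde\Gamma$ be the group of crepant birational self-maps over $S$. Its elements are pseudo-automorphisms of $\tilde X$.

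An automorphism of $(X_\eta,\Delta_\eta)$ multiplies a log pluricanonical form by a root of unity \cite{FG14}. That form determines all discrepancies, up to a term pulled back from $S$. Hence $\Aut(X_\eta,\Delta_\eta)\subset\tilde\Gamma$.

Let $V\subset N^1(\tilde X/S)$ be the span of the vertical divisors. Then $V\subset\Eff(\tilde X/S)$. Pullback followed by extension defines an equivariant map
\[
\iota:\Pic(X_\eta)_\Q\to N^1(\tilde X/S)/V .
\]

Step 1. We find a rational polyhedral cone $\Pi\subset\Eff(\tilde X/S)$ such that $\tilde\Gamma\cdot\Pi\supset\pi^*\Amp(X/S)_\Q$.

Let $H_1,\dots,H_r$ be effective divisors generating $P_\eta$. Let $B$ be the group of $K$-points of the abelian variety $\Aut^0(X_\eta,\Delta_\eta)$, written additively. Put $\varphi_H(g)=gH-H$. This is additive in $g$ and in $H$, and it vanishes in $\Pic(X_\eta)_\Q$ when $H\equiv0$. If $H$ is ample, then $\varphi_H$ maps $B_\Q$ onto the numerically trivial classes in $\Pic(X_\eta)_\Q$, by the main theorem of \cite[\S4]{Li23}.

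Choose $g_1,\dots,g_l\in B$ whose images under $(\iota\varphi_{H_1},\dots,\iota\varphi_{H_r})$ span the image of $B_\Q$. For $J\subset\{1,\dots,l\}$, put $g_J=\sum_{j\in J}g_j$. Let $\Pi$ be generated by $V$ and effective extensions of the divisors $g_JH_i$.

Let $D\in\Amp(X/S)_\Q$. Choose $g'\in\Aut(X_\eta,\Delta_\eta)$ with $g'D_\eta\equiv H=\sum a_iH_i$, where $a_i\in\Q_{\ge0}$. Then $H$ is ample. So there are rational numbers $c_j$ with
\[
\iota(g'D_\eta)=\iota(H)+\sum_jc_j\,\iota\varphi_H(g_j).
\]
Applying $-\sum\lfloor c_j\rfloor g_j$, we may assume that $0\le c_j<1$. The right side equals
\[
\sum_ia_i\,\iota\Bigl(H_i+\sum_jc_j\varphi_{H_i}(g_j)\Bigr).
\]
Each term in parentheses is a convex combination of the classes $g_JH_i$. So a translate of $\pi^*D$ lies in $\Pi$.

Step 2. We pass from $\tilde\Gamma$ to $\Aut(X/S,\Delta)$.

By Theorem \ref{thm: MMP}(1) and the Shokurov decomposition \cite[\S2.2]{Li23}, $\Pi$ is a finite union of relatively open rational polyhedral cones $\sigma$. On each of them the ample model is constant and the negative part is linear.

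Suppose that $\gamma\sigma$ meets $\pi^*\Amp(X/S)$ for some $\gamma\in\tilde\Gamma$. Then the negative part vanishes on $\gamma\sigma$, and the ample model is $X$. So $\gamma\sigma\subset\pi^*\Amp(X/S)$. If $\gamma'$ has the same property, then $\gamma'\gamma^{-1}$ sends an ample class on $X$ to an ample class on $X$. It therefore belongs to $\Aut(X/S,\Delta)$.

Choose one $\gamma$ for each such $\sigma$. The closures of the cones $\gamma\sigma$ generate a rational polyhedral cone $\Pi_X\subset\Nef^e(X/S)$. By Step 1,
\[
\Aut(X/S,\Delta)\cdot\Pi_X\supset\Amp(X/S)_\Q .
\]

Step 3. We obtain a fundamental domain.

The cone $\Nef(X/S)$ contains no line. By Looijenga's criterion \cite{Loo14}, in the form for rational points given in \cite[\S3]{Li23}, $\Nef^+(X/S)$ has a rational polyhedral fundamental domain $\Pi'$. By the Siegel property \cite[Theorem 3.8]{Loo14}, the translates of $\Pi_X$ cut out only finitely many subsets of $\Pi'$. These subsets are closed and cover a dense subset of $\Pi'$, so they cover $\Pi'$. Thus $\Nef^+(X/S)\subset\Nef^e(X/S)$.

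The reverse inclusion follows from the Shokurov decomposition, applied to the cone spanned by the components of a nef effective divisor. Finally, a contraction is determined by the face of $\Nef^e(X/S)$ whose relative interior contains the pulled back ample classes. The cone $\Pi'$ meets the relative interiors of only finitely many faces. So there are finitely many contractions up to $\Aut(X/S,\Delta)$.
\end{proof}

\subsection{Generic Picard number two}

\begin{proof}[Proof of Theorem \ref{thm: main}]
We verify the hypothesis of Theorem \ref{thm: lift}. It is clear if $\rho(X_\eta)\le1$, so let $\rho(X_\eta)=2$.

Suppose that both extremal rays of $\Nef(X_\eta)$ are rational. By Theorem \ref{thm: MMP}(2), they are represented by effective divisors over $\bar K$. Summing Galois conjugates gives effective divisors over $K$ on the same rays. We take $P_\eta=\Nef(X_\eta)$.

Suppose that one ray is irrational, and let $R$ be the extremal ray of curves orthogonal to it. If $\Delta_\eta\ne0$, then $\Delta_\eta\cdot R\ne0$, because $R$ is irrational. Then $R$ is negative for one of the klt pairs $(X_\eta,(1\pm\epsilon)\Delta_\eta)$, contrary to the cone theorem. Hence $\Delta_\eta=0$.

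Theorem \ref{thm: ray} now gives an automorphism $g$ of infinite order on $N^1(X_\eta)$. After squaring $g$, the two extremal rays of $\Nef(X_\eta)$ are eigenrays with reciprocal eigenvalues. For an ample divisor $A$, the translates of the cone $P_\eta$ spanned by $A$ and $gA$ cover $\Amp(X_\eta)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: models}]
By \cite[Theorem 1.4]{Li23} and Theorem \ref{thm: MMP}(1), it suffices to find a rational polyhedral cone in $\Eff(X_\eta)$ whose translates under pseudo-automorphisms cover the movable cone. We may assume that $\rho(X_\eta)=2$.

If some pseudo-automorphism $g$ has infinite order on $N^1(X_\eta)$, then the eigenrays of $g^2$ are irrational and bound the pseudo-effective cone. We take the cone spanned by $A$ and $g^2A$, with $A$ ample.

Otherwise the pseudo-automorphism group has finite image. By hypothesis, there are then finitely many marked small $\Q$-factorial modifications. The proof of Theorem \ref{thm: main} shows that each of their nef cones is spanned by two rational effective classes. The movable cone lies in the union of these nef cones, and we take the cone that they span.
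\end{proof}

\end{document}
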